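\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\hgt}{\mathrm{ht}\,}
\newcommand{\len}{\mathrm{length}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\wh}{\widehat}
\newcommand{\lra}{\longrightarrow}

\begin{document}
\title{\textbf{Quadratic Forms over Fraction Fields of Henselian Domains of Arbitrary Dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}
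\maketitle

\begin{abstract}
We study the local-global principle for isotropy, with respect to divisorial valuations, over the fraction field of an excellent henselian local domain of any dimension $n$. When the residue field is finite of odd characteristic, we prove the principle for all quadratic forms of rank $\ge 2^n+3$. This bound is optimal for every $n\ge 3$: over every regular ring of this kind the principle fails in rank $2^n+2$. In dimension three we find all the ranks in which it fails for regular rings. They are $4,\dots,10$ over $\mathbb{F}_p(\!(x,y,z)\!)$, $4,5,6$ over $\mathbb{C}(\!(x,y,z)\!)$, and all ranks $\ge 4$ over $\mathbb{R}(\!(x,y,z)\!)$.
\end{abstract}

\section{Introduction}\label{sec1}

Fields attached to henselian local rings have much in common with number fields, and one would like to know how far the Hasse--Minkowski theorem carries over to them. Let $R$ be an excellent henselian local domain of dimension $n\ge1$ in which $2$ is invertible, with fraction field $K$ and residue field $k$. The role of the places is played by the set $\Omega_R$ of \emph{divisorial valuations} of $K$, those given by codimension $1$ points of normal schemes proper and birational over $\Spec R$. A quadratic form over $K$ is \emph{locally isotropic} if it is isotropic over the completion $K_v$ for all $v\in\Omega_R$. The \emph{local-global principle holds in rank} $r$ if every locally isotropic form of rank $r$ is isotropic over $K$.

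The case $n=2$ has been studied at length. The principle can fail in rank $2$ (\cite[Thm.~1.5]{Ja}). It holds in ranks $3$ and $4$, by Colliot-Th\'el\`ene--Ojanguren--Parimala (\cite{CTOP}) for finite $k$ and by Hu (\cite[Thm.~1.1]{Hu12}) in general. In \cite{Hu13}, which is our starting point, Hu proved it in rank $5$ for finite $k$ and showed that $u(K)=8$. Harbater--Hartmann--Krashen (\cite[Coro.~4.7]{HHK15}) then obtained all ranks $\ge3$ for complete rings that are regular or equicharacteristic, and Becher--Grimm--Gupta (\cite{BGG}) recently reduced the set of valuations needed. These proofs rest on the geometry of surfaces or on patching over curves. First steps towards patching in higher dimension are taken in \cite{Me2}, but we know of no local-global principle in the literature for general quadratic forms over $K$ when $n\ge3$.

\medskip

In this paper we keep the hypotheses of \cite{Hu13} and remove the restriction on the dimension. Our main results are the following two theorems.

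\begin{thm}\label{thmA}
Let $R$ be an excellent henselian local domain of dimension $n\ge1$ whose residue field is finite of odd characteristic, and let $K$ be its fraction field.

Then every locally isotropic quadratic form of rank $\ge 2^n+3$ over $K$ is isotropic.
\end{thm}

\begin{thm}\label{thmB}
In the situation of Thm.~$\ref{thmA}$, assume that $R$ is regular and that $n\ge3$.

Then the local-global principle fails over $K$ in every rank $r$ with $2^{n-1}+3\le r\le 2^n+2$.
\end{thm}

So the bound in Thm.~\ref{thmA} is optimal for every $n\ge3$. Dimension $2$ is exceptional. There Thm.~\ref{thmA} gives only the ranks $\ge 7$, whereas Hu's theorem covers the rank $5=2^2+1$, whose analog $2^n+1$ is excluded in higher dimension by Thm.~\ref{thmB}. We also obtain the following complete lists.

\begin{coro}\label{coroC}
$(\mathrm{i})$ Let $n\ge3$ and $r\ge2$. The local-global principle holds in rank $r$ for all rings of dimension $\le n$ as in Thm.~$\ref{thmA}$ if and only if $r\ge 2^n+3$.

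$(\mathrm{ii})$ Let $R$ be an excellent henselian regular local ring of dimension $3$ with residue field $k$ of characteristic $\ne2$. The ranks $r\ge 2$ in which the principle fails are exactly
\[
\begin{array}{ll}
4\le r\le 10 & \text{if $k$ is finite,}\\
4\le r\le 6 & \text{if $k$ is algebraically closed,}\\
4\le r & \text{if $k$ is formally real.}
\end{array}
\]
\end{coro}

The main step towards Thm.~\ref{thmA} is a criterion that makes no assumption on the residue field beyond its characteristic. We write $i_W$ for the Witt index.

\begin{thm}\label{thmD}
Let $R$ be a noetherian henselian local domain of dimension $n$ with $2\in R^*$, let $K$ be its fraction field, and let $f$ be a nonzero element of its maximal ideal. Let $q$ be a nonsingular quadratic form in at least $2n+1$ variables over $R[1/f]$. Assume that

$(\mathrm{a})$ $q$ is isotropic over the completion $K_w$ for every rank $1$ valuation $w$ of $K$ with $w(R)\ge0$ and $w(f)>0$;

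$(\mathrm{b})$ $i_W(q_{\kappa(\fp)})>\hgt\fp$ for every nonzero prime ideal $\fp$ of $R[1/f]$.

Then $q$ is isotropic over $K$.
\end{thm}

The proof patches local zeros in the $f$-adic topology, in the spirit of \cite{HHK09} and \cite{Me1}. Over a curve one can patch with meromorphic functions, because their poles can be avoided. In higher dimension we work with unimodular vectors instead, and condition (b) supplies the approximation theorem needed for them. Condition (a) follows from local isotropy by Gabber's local uniformization. To verify (b) we must bound the $u$-invariants of the fields $\kappa(\fp)$. For this we adapt Heath-Brown's treatment of systems of $p$-adic quadratic forms (\cite{HB}), combined with extensions of odd degree as in Leep's work (\cite{Le}). The counterexamples come from a line bundle on the hypersurface $z^2=xy$ that does not extend to $\Spec R$.

\medskip

Section \ref{sec2} collects the results that we quote and compares divisorial valuations with general ones. Thm.~\ref{thmD} is proved in section \ref{sec3} and Thm.~\ref{thmA} in section \ref{sec4}. Section \ref{sec5} contains the proofs of Thm.~\ref{thmB} and Coro.~\ref{coroC}.

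The following conventions apply throughout.

$\bullet$ Rings are commutative and contain $1/2$. The zero ring has dimension $-1$. The residue field of a prime ideal $\fp$ is $\kappa(\fp)$, and the maximal ideal of a local ring $S$ is $\fm_S$.

$\bullet$ A \emph{quadratic space} is a finite projective module of constant rank with a nonsingular quadratic form $q$. Its polar form is $b(u,v)=q(u+v)-q(u)-q(v)$.

$\bullet$ For a field $F$, $u(F)$ is the supremum of the ranks of anisotropic forms over $F$. We put $\langle\!\langle a_1,\dots,a_m\rangle\!\rangle=\bigotimes_i\langle1,-a_i\rangle$ and write $(a_1,\dots,a_m)\in H^m(F,\mathbb{Z}/2)$ for the corresponding symbol.

$\bullet$ A ring homomorphism is \emph{regular} if it is flat with geometrically regular fibers.

\section{Some preliminaries}\label{sec2}

\subsection{Results from the literature}

We freely use Springer's two theorems, on extensions of odd degree and on forms over henselian valued fields (see \cite{Lam}). We also need the following.

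\begin{thm}\label{quoted}
$(\mathrm{i})$ \textup{(Popescu, \cite{Po})} A regular homomorphism of noetherian rings is a filtered colimit of smooth ones. Over an excellent henselian local ring, a solution of a polynomial system in the completion can be approximated by solutions in the ring.

$(\mathrm{ii})$ \textup{(Andr\'e, \cite{An})} A flat local homomorphism of noetherian local rings is regular if its source is excellent and its closed fiber is geometrically regular.

$(\mathrm{iii})$ \textup{(Eisenbud--Evans, \cite{EE}; see \cite[Coro.~2.13]{BS})} Let $E$ be a finite projective module of rank $>\dim B$ over a noetherian ring $B$, and let $w\in E$ and $y\in B$. There is $z\in E$ such that $w+yz$ is nonzero in $E\otimes\kappa(\fp)$ for all primes $\fp\not\ni y$.

$(\mathrm{iv})$ \textup{(Gabber, \cite[Exp.~IX, Thm.~1.1 and Exp.~II, \S3]{ILO})} Let $X$ be an integral noetherian excellent $\mathbb{Z}[1/2]$-scheme and $Z\subsetneq X$ a closed subset. There are a proper surjection $Y\to X$ from an integral scheme, generically finite of odd degree, a Nisnevich covering $(V_j\to Y)$, and $X$-morphisms $V_j\to X_j$ with the following properties. Each $X_j$ is regular and integral, it is of finite type, dominant and generically finite over $X$, and the preimage of $Z$ in $X_j$ is the support of a simple normal crossing divisor.

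$(\mathrm{v})$ \textup{(Kato, \cite[\S1]{Ka})} On an excellent $\mathbb{Z}[1/2]$-scheme, the residue maps between the mod $2$ Galois cohomology groups of the residue fields form a complex.
\end{thm}

\subsection{Divisorial valuations and rank one valuations}

The next argument is modeled on the proof of \cite[Thm.~3.1]{CTPS}, with Gabber's theorem in place of resolution of singularities. For dimension $2$, see also \cite{BGG}.

\begin{prop}\label{rankone}
Let $R$ be an excellent domain with fraction field $K$. A locally isotropic form $q$ over $K$ is isotropic over $K_w$ for every rank $1$ valuation $w$ with $w(R)\ge0$.
\end{prop}
\begin{proof}
Choose $0\ne f\in R$ with $w(f)>0$ such that $q$ is diagonal with entries in $R$ dividing $f$. Apply Thm.~\ref{quoted} (iv) to $V(f)\subset\Spec R$. The algebra $K(Y)\otimes_KK_w$ has odd dimension, so it has a residue field $M$ of odd degree over $K_w$. The valuation ring $\mathcal O_M$ is henselian. By properness $\Spec\mathcal O_M$ maps to $Y$, hence to some $V_j$, and hence to $X_j$.

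Let $\xi\in X_j$ be the image of the closed point and $t_1,\dots,t_m$ a regular system of parameters at $\xi$ adapted to the divisor of $f$. We have $m\ge1$ since $w(f)>0$. Over $K(X_j)\subseteq M$,
\[
q\cong\mathop{\perp}_{\varepsilon\in\{0,1\}^m}t^{\varepsilon}q_\varepsilon\,,
\]
where the $q_\varepsilon$ are diagonal forms whose entries are units at $\xi$.

The $t_1$-adic valuation of $K(X_j)$ restricts to a discrete valuation $v$ of $K$, with center $\fc$ on $R$. By the dimension formula, $\kappa(v)$ has transcendence degree $\hgt\fc-1$ over $\kappa(\fc)$. Adjoin lifts of a transcendence basis to $R$ and normalize. The center of $v$ on the resulting ring has height $1$, so $v\in\Omega_R$. Thus $q$ is isotropic over the $t_1$-adic completion of $K(X_j)$. This field has a valuation with residue field $\kappa(\xi)$ whose value group is freely generated by the values of the $t_i$. Hence some $q_\varepsilon$ is isotropic over $\kappa(\xi)$. By Hensel's lemma $q$ is isotropic over $M$, and therefore over $K_w$.
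\end{proof}

\section{Patching of isotropic vectors}\label{sec3}

For a quadratic space $(E,q)$ over a ring $A$ and an $A$-algebra $A'$, let $C_q(A')$ be the set of unimodular $v\in E\otimes A'$ with $q(v)=0$. The functor $C_q$ is a smooth quasi-affine $A$-scheme.

\subsection{An approximation theorem}

A ring $B$ with a unit $h$ will be called \emph{$h$-adic} if $B=B_0[1/h]$ for a noetherian, $h$-adically complete subring $B_0\ni h$. The subgroups $h^jB_0$ define a topology on $B$ in which $B^*$ is open. Quotients of $B$ are $h$-adic for the quotient topology. For $x\in B$, the $B_0$-module $xB\cap B_0$ is finitely generated, so it lies in $h^{-e}xB_0$ for some $e$. Consequently:
\begin{equation}\label{open}
\text{a null sequence in $xB$ is the product of $x$ and a null sequence in $B$.}
\end{equation}

\begin{prop}\label{approx}
Let $A$ be a noetherian ring of dimension $\le d$ and $q$ a quadratic space of rank $\ge2d+3$ over $A$ such that
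\begin{equation}\label{star}
i_W(q_{\kappa(\fp)})>\hgt\fp\qquad\text{for all }\fp\in\Spec A\,.
\end{equation}

$(\mathrm{i})$ The set $C_q(A)$ is nonempty.

$(\mathrm{ii})$ Let $h\in A^*$ and let $B$ be an $h$-adic $A$-algebra of dimension $\le d$ in which $A$ has dense image. Then $C_q(A)$ has dense image in $C_q(B)$.
\end{prop}
\begin{proof}
We use induction on $d$, the case $d=-1$ being trivial. We first prove (ii) under the additional assumption $C_q(A)\ne\emptyset$. Then $q$ splits off a hyperbolic plane:
\[
E=A\oplus A\oplus E',\qquad q(x,y,w)=q'(w)-xy\,.
\]
For $z\in E'\otimes B$ consider the isometries
\[
\begin{split}
\sigma_z(x,y,w)&=(x,\;y+b(w,z)+xq'(z),\;w+xz)\,,\\
\tau_z(x,y,w)&=(x+b(w,z)+yq'(z),\;y,\;w+yz)\,.
\end{split}
\]
Let $\overline C$ be the closure of the image of $C_q(A)$ in $C_q(B)$. As $E'$ is dense in $E'\otimes B$, the set $\overline C$ is stable under all $\sigma_z$ and $\tau_z$. Let $v=(x,y,w)\in C_q(B)$. We show that $v\in\overline C$.

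\emph{Step 1.} Choose $z$ for $w$ and $y$ as in Thm.~\ref{quoted} (iii), and replace $v$ by $\tau_z v$. Then $(x,w)$ is unimodular. Indeed, $w$ can vanish only at primes containing $y$, and at such a prime $x$ does not vanish. Choose $\alpha\in B$ and $u\in E'\otimes B$ with $\alpha x+b(w,u)=1$. For $\delta,t\in B$, the vector $(x+\delta,\,y-t\alpha,\,w+tu)$ is isotropic if and only if
\[
t(1+\alpha\delta)+t^2q'(u)=\delta y\,.
\]
For small $\delta$ this equation has a solution $t$ that tends to $0$ with $\delta$.

The elements of $A$ that avoid a given finite set of primes are dense in $B$. To see this, we may assume there are no inclusions among the primes. Given $a\in A$, choose $a_0$ lying in exactly those that do not contain $a$, and take $a+h^ja_0$ with $j$ large. Since $\overline C$ is closed, we may thus assume that $x$ comes from an element of $A$, again called $x$, that lies in no minimal prime of $A$ or of $B$, and that $(x,w)$ is still unimodular.

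\emph{Step 2.} The rings $A/x$ and $B/x$ have dimension $\le d-1$. The space $q'$ has rank $\ge2d+1$ and satisfies \eqref{star} over $A/x$, since Witt indices have dropped by $1$ and heights by at least $1$. By induction, the class of $w$ is the limit in $C_{q'}(B/x)$ of a sequence in $C_{q'}(A/x)$. Lift this sequence to vectors $w_i\in E'$ and write $q'(w_i)=xy_i$. Then
\[
v_i:=(x,y_i,w_i)\in C_q(A)\,.
\]
Choose $\varepsilon_i\to0$ in $E'\otimes B$ with $w+\varepsilon_i\equiv w_i\bmod x$. The elements $q'(w+\varepsilon_i)-xy$ form a null sequence in $xB$. By \eqref{open} they equal $x\eta_i$ with $\eta_i\to0$. So the vectors
\[
v_i':=(x,\,y+\eta_i,\,w+\varepsilon_i)\in C_q(B)
\]
converge to $v$.

\emph{Step 3.} It remains to see that $v'_i\in\overline C$. For a suitable $z$, the vectors $\sigma_zv_i$ and $v_i'$ have the same third coordinate. Then $v_i'-\sigma_zv_i=(0,\delta,0)$ with $x\delta=0$. Choose $z'$ with $b(w+\varepsilon_i,z')\equiv1\bmod x$. Then $v'_i=\sigma_{\delta z'}\sigma_zv_i\in\overline C$, as required.

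\smallskip

We now prove (i), which also removes the additional assumption. By smoothness we may assume that $A$ is reduced. By \eqref{star} at the minimal primes, $C_q(A[1/h])\neq\emptyset$ for some nonzerodivisor $h$. By induction $C_q(A/h)\ne\emptyset$, so by smoothness there is $\hat v\in C_q(\wh A)$, where $\wh A$ is the $h$-adic completion. Apply what was just proved to $A[1/h]\to\wh A[1/h]$. We get $v\in C_q(A[1/h])$ with $v-\hat v\in h(E\otimes\wh A)$. Then $v$ lies in $E$, and it is unimodular both on $V(h)$ and outside $V(h)$.
\end{proof}

\subsection{Gluing two patches}

Let $R,f,q$ be as in Thm.~\ref{thmD}, and let $r$ be the rank of $q$. A ring $S$ with $R\subseteq S\subseteq K$ is \emph{admissible} if $S[1/f]$ is a localization of $R[1/f]$. It is \emph{good} if there are $v,u\in S[1/f]^r$ with
\begin{equation}\label{good}
b(v,u)\in1+fS\qquad\text{and}\qquad q(v)q(u)\in fS\,.
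\end{equation}
If $S$ is finitely generated over $R$, let $\wh S$ be its $f$-adic completion and put $S^\sharp=\wh S[1/f]$. Then $\dim\wh S\le\dim S\le n$ and $f$ lies in the Jacobson radical of $\wh S$. So $S^\sharp$ is an $f$-adic ring of dimension $\le n-1$.

\begin{lemma}\label{goodlemma}
For an admissible ring $S$ that is finitely generated over $R$, the following are equivalent:

$(\mathrm{i})$ $S$ is good.

$(\mathrm{ii})$ The map $S[1/f]\to S^\sharp$ factors through an \'etale $S[1/f]$-algebra $A$ with $C_q(A)\ne\emptyset$.

$(\mathrm{iii})$ $C_q(S^\sharp)\ne\emptyset$.

If $R$ is good, then $q$ is isotropic over $K$.
\end{lemma}
\begin{proof}
Assume \eqref{good} and put $s=b(v,u)$ and $\Delta=s^2-4q(v)q(u)\in1+fS$. Adjoin $\sqrt\Delta$ to $S[1/f]$ and invert $\sqrt\Delta\,(s+\sqrt\Delta)$. Over the resulting \'etale algebra $A$, the vector
\[
v'=v-\frac{2q(v)}{s+\sqrt\Delta}\,u
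\]
satisfies $q(v')=0$ and $b(v',u)=\sqrt\Delta$. As $\Delta$ has a square root in $1+f\wh S$, the algebra $A$ maps to $S^\sharp$. If $S=R$, such a square root exists in the henselian ring $R$, so $A$ maps to $K$. This proves (i)$\Rightarrow$(ii) and the last assertion. The implication (ii)$\Rightarrow$(iii) is clear. Given $v\in C_q(S^\sharp)$, choose $u$ with $b(v,u)=1$. Close enough approximations of $v$ and $u$ over $S[1/f]$ satisfy \eqref{good}.
\end{proof}

\begin{lemma}\label{glue}
Let $S$ be admissible and $0\neq g\in S[1/f]$. If $S[g]$ and $S[1/g]$ are good, then so is $S$.
\end{lemma}
\begin{proof}
The ring $S$ is a filtered union of finitely generated admissible rings, and \eqref{good} involves finitely many elements. So we may assume that $S$ is finitely generated over $R$. Put $S_1=S[g]$, $S_2=S[1/g]$ and $S_0=S[g,1/g]=S_1+S_2$. The spectra of $S_1$ and $S_2$ cover a blow-up of $\Spec S$. Hence $S_1\cap S_2$ is a finite $S$-module, and it is contained in $S[1/f]$. The exact sequence $0\to S_1\cap S_2\to S_1\oplus S_2\to S_0\to0$ has no $f$-torsion, so it stays exact after completion. Thus $\wh S_1\oplus\wh S_2\to\wh S_0$ is surjective, and
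\begin{equation}\label{MV}
0\lra S^\sharp\lra S_1^\sharp\oplus S_2^\sharp\lra S_0^\sharp\lra0
\end{equation}
is exact.

We first show that every isometry $\gamma$ of $q$ over $S_0^\sharp$ close enough to $1$ is a product $\gamma_2\gamma_1$ of isometries $\gamma_i$ over $S_i^\sharp$. This is the usual Cartan argument (cf.\ \cite[\S2]{HHK09}). Let $X^*$ denote the adjoint of a matrix $X$ with respect to $b$. Choose $e\ge0$ such that $f^eX^*$ has entries in $\wh S_i$ whenever $X$ does. Suppose that $\gamma=1+X$ with $X\in f^jM_r(\wh S_0)$ and $j>2e$. Write $X=X_1+X_2$ with $X_i\in f^jM_r(\wh S_i)$, and put
\[
Y_i=(X_i-X_i^*)/4\,,\qquad\delta_i=(1+Y_i)(1-Y_i)^{-1}.
\]
Then $\delta_i$ is an isometry congruent to $1$ modulo $f^{j-e}$. Since $X+X^*=-X^*X$, we have $\delta_2^{-1}\gamma\delta_1^{-1}\equiv1\bmod f^{2j-2e}$. As $2j-2e>j$, iteration gives convergent products $\gamma_1,\gamma_2$ with $\gamma=\gamma_2\gamma_1$.

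Now take $v_1\in C_q(S_1^\sharp)$, and take an \'etale $S_2[1/f]$-algebra $A\to S_2^\sharp$ with $C_q(A)\neq\emptyset$. The ring $A$ is \'etale over $R[1/f]$, so its dimension is $\le n-1$ and its primes have the same heights as their contractions. Condition \eqref{star} holds at its minimal primes because $C_q(A)\ne\emptyset$, and at the others by hypothesis (b). The image of $A$ in $S_0^\sharp$ is dense, since $S_2[1/f]=S_0[1/f]$. By Prop.~\ref{approx}, there is $v_2\in C_q(S^\sharp_2)$ whose image over $S_0^\sharp$ is as close to that of $v_1$ as we wish.

Over $S_0^\sharp$, choose coordinates as in the proof of Prop.~\ref{approx} with $v_1=(1,0,0)$, and write $v_2=(x,y,w)$. The isometry $\gamma=\sigma_{w/x}\circ\mathrm{diag}(x,x^{-1},1)$ is close to $1$ and sends $v_1$ to $v_2$. Write $\gamma=\gamma_2\gamma_1$. By \eqref{MV}, the vectors $\gamma_1v_1$ and $\gamma_2^{-1}v_2$ come from a vector $v$ over $S^\sharp$, and $q(v)=0$.

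Finally, $v$ is unimodular. Indeed, let $\fP$ be a prime of $\wh S$ not containing $f$. Embed $\wh S/\fP$ in a complete discrete valuation ring in which $f$ is not a unit. That ring contains the image of $g$ or its inverse, so the map to it from $\wh S$ factors through $\wh S_1$ or $\wh S_2$. Hence $v$ does not vanish at $\fP$. By Lemma~\ref{goodlemma}, $S$ is good.
\end{proof}

\subsection{The isotropy criterion}

\begin{proof}[Proof of Thm.~$\ref{thmD}$]
Suppose that $q$ is anisotropic over $K$, so that $R$ is not good. By Zorn's lemma, there is a ring $V$ that is maximal among the admissible rings that are not good. The element $f$ is not a unit of $V$, for otherwise \eqref{good} would hold with $v=u=0$. By Lemma~\ref{glue} and maximality,
\begin{equation}\label{val}
g\in V\quad\text{or}\quad1/g\in V\qquad\text{for every nonzero }g\in V[1/f]\,.
\end{equation}
Let $\mathfrak n$ be a maximal ideal of $V[1/f]$. Its residue field is $\kappa(\fp)$, where $\fp=\mathfrak n\cap R[1/f]$. By \eqref{val} we have $\mathfrak n\subseteq V$, hence $\mathfrak n=f\mathfrak n\subseteq fV$, and $\overline V=V/\mathfrak n$ is a valuation ring of $\kappa(\fp)=\overline V[1/f]$ in which $f$ is not a unit. Localizing $\overline V$ at the radical of $f$ gives a rank $1$ valuation $w$ with $w(R)\ge0$ and $w(f)>0$, for which $f\overline V$ is open.

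The form $q$ is isotropic over the completion $\kappa(\fp)_w$, by (a) if $\fp=0$ and by (b) otherwise. Approximating an isotropic vector and a vector dual to it, we find $v,u\in\kappa(\fp)^r$ with $b(v,u)\in1+f\overline V$ and $q(v)q(u)\in f\overline V$. Since $\mathfrak n\subseteq fV$, any lifts of $v$ and $u$ show that $V$ is good. This is a contradiction.
\end{proof}

\begin{coro}\label{corou}
Let $R$ and $f$ be as in Thm.~$\ref{thmD}$. Let $N\ge n$ be an integer such that $u(\kappa(\fp))\le2^{N-\hgt\fp}$ for all nonzero primes $\fp$ of $R[1/f]$.

Then every nonsingular form of rank $\ge2^{N-1}+3$ over $R[1/f]$ that satisfies condition $(\mathrm{a})$ of Thm.~$\ref{thmD}$ is isotropic over $K$.
\end{coro}
\begin{proof}
We have $2^{N-1}+3\ge2n+1$. A nonzero prime of $R[1/f]$ has height $h$ with $1\le h\le N-1$. The Witt index there is an integer $\ge(2^{N-1}+3-2^{N-h})/2$, so it is at least
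\[
2^{N-h-1}(2^{h-1}-1)+2\ \ge\ h+1\,.\qedhere
\]
\end{proof}

\section{The case of a finite residue field}\label{sec4}

To apply Coro.~\ref{corou} we need the following bound, which for $n=2$ is \cite[Thm.~1.2]{Hu13}.

\begin{prop}\label{ubound}
If $R$ and $K$ are as in Thm.~$\ref{thmA}$, then $u(K)\le2^{n+1}$.
\end{prop}

As in \cite{HB}, we minimize a system of quadratic forms and then find a smooth zero of its reduction. Over a discrete valuation ring, minimization terminates because a discriminant decreases. The first two subsections replace this argument in higher dimension.

\subsection{Stable systems}

Let $A$ be an excellent regular domain of finite dimension. A \emph{system} is a symmetric bilinear map $\Phi:L\times L\to P$ of finite $A$-modules. Let $S$ be a regular local $A$-algebra, and write $L_S=L\otimes S$ and $P_S=P\otimes S$. A \emph{pair} over $S$ consists of submodules $L'\subseteq L_S$ and $P'\subseteq P_S$ of finite colengths $\lambda$ and $\sigma$ such that $\Phi(L',L')\subseteq P'$. For a real number $c>0$, the pair is \emph{$c$-unstable} if
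\[
2^{\dim S}\lambda<c\,\sigma\,.
\]
If there is no such pair, $\Phi$ is \emph{$c$-stable over} $S$. This depends only on the completion of $S$.

A \emph{chain} over $S$ consists of increasing sequences of submodules $L_j\subseteq L_S$ and $P_j\subseteq P_S$ $(j\ge0)$ of finite colengths $\lambda_j$ and $\sigma_j$ such that $\Phi(L_i,L_j)\subseteq P_{i+j}$. Each $(L_j,P_{2j})$ is then a pair.

\begin{lemma}\label{basechange}
Let $S\to S'$ be a regular local homomorphism of regular local $A$-algebras, and assume that $\Phi$ is $c$-stable over $S$.

$(\mathrm{i})$ If $\dim S'>\dim S$, then $\Phi$ is $c$-stable over $S'$.

$(\mathrm{ii})$ In any case, a chain over $S'$ with $\lambda_j=\sigma_j=0$ for large $j$ satisfies
\[
2^{\dim S'+1}\sum\lambda_j\ \ge\ c\sum\sigma_j\,.
\]
\end{lemma}
\begin{proof}
Part (ii) follows from (i), applied to the pair $(\bigoplus L_jT^j,\bigoplus P_jT^j)$ over the localization of $S'[T]$ at $(\fm_{S'},T)$. We prove (i) in three steps. Let $\kappa\subseteq\kappa'$ be the residue fields of $S$ and $S'$.

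\emph{Step 1: $S'$ is a localization of a polynomial ring over $S$.} Here we allow $\dim S'=\dim S$, so we may assume there is one variable $T$. Given a pair $(L',P')$ over $S'$, let $L_j\subseteq L_S$ consist of the coefficients of $T^j$ in those elements of $L_S[T]$ of degree $\le j$ that map to $L'$. Define $P_j$ likewise. This is a chain over $S$, and $\lambda_0+\dots+\lambda_j$ is the $S$-length of the image in $L_{S'}/L'$ of the polynomials of degree $\le j$.

If $\dim S'=\dim S$, then $S'$ is the localization at $\fm_S[T]$. The growth of these lengths shows that $\lambda_j=\lambda$ and $\sigma_j=\sigma$ for large $j$, so the pair is not $c$-unstable. Otherwise $\sum\lambda_j=[\kappa':\kappa]\lambda$ and $\sum\sigma_j=[\kappa':\kappa]\sigma$, and we conclude from
\[
2^{\dim S+1}\sum\lambda_j\ \ge\ 2c\sum\sigma_{2j}\ \ge\ c\sum\sigma_j\,.
\]

\emph{Step 2: $S'$ is essentially smooth over $S$.} Let $m$ be the rank of $\Omega_{S'/S}$. Then $\dim\Omega_{\kappa'/\kappa}\le m$, and $\kappa'/\kappa$ has transcendence degree $<m$ because $\dim S'>\dim S$. So $\kappa'$ is finite and separable over some $\kappa(t_1,\dots,t_m)$, with $t_m$ algebraic over $\kappa_1=\kappa(t_1,\dots,t_{m-1})$. Being generated by $t_m$ and separable elements, the extension $\kappa'/\kappa_1$ is simple. Thus $\kappa'/\kappa$ has $m$ generators. Since $\fm_{S'}$ maps onto the kernel of $\Omega_{S'/S}\otimes\kappa'\to\Omega_{\kappa'/\kappa}$, they have lifts whose differentials form a basis of $\Omega_{S'/S}$. These lifts make $S'$ essentially \'etale over a localization of $S[T_1,\dots,T_m]$ with the same residue field. The completions agree, and Step 1 applies.

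\emph{Step 3: the general case.} By Thm.~\ref{quoted} (i), $S'$ is a filtered colimit of essentially smooth local $S$-algebras $S_\alpha$. For large $\alpha$, a regular system of parameters $\mathbf y$ of $S'$ comes from $S_\alpha$, where it is part of a regular system of parameters. It then generates a prime $\fq_\alpha$ of height $\dim S'$, which contains $\fm_S$ for large $\alpha$.

The functor $\mathrm{Ext}^1(S_\alpha/\fq_\alpha,-)$ is computed by the Koszul complex of $\mathbf y$, whose cohomology commutes with filtered colimits. By induction on $l$, an $S'$-module of length $l$ therefore descends to a successive extension of $l$ copies of $S_\alpha/\fq_\alpha$. Apply this to the two quotients defined by a pair over $S'$. For large $\alpha$ the surjections onto them descend too, and their kernels satisfy $\Phi(L'_\alpha,L'_\alpha)\subseteq P'_\alpha$. Localizing at $\fq_\alpha$ gives a pair with the same colengths, to which Step 2 applies.
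\end{proof}

\subsection{Minimization}

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. The words ``almost all $i$'' and limits in $i$ refer to $\mathcal U$. For regular local $A$-algebras $S_i$ of the same dimension $h$, put
\[
S_\infty=\varprojlim_j\ \prod\nolimits_{\mathcal U}S_i/\fm_{S_i}^j\,.
\]
This is the cataproduct of \cite{Sch}. It is a complete local ring whose graded ring is a polynomial ring in $h$ variables, so it is regular of dimension $h$. The \emph{limit} of submodules $N_i\subseteq L_{S_i}$ is the submodule of $L_{S_\infty}$ generated by the image of $\prod N_i$, and similarly for $P$. Limits preserve sums and inclusions of the form $\Phi(N,N')\subseteq N''$. If the $N_i$ have bounded colengths, then their limit has the same colength as almost all $N_i$.

We call the sequence $(S_i)$ \emph{$c$-controlled} if for every nonmaximal prime $\fP$ of $S_\infty$, lying over a prime $\fp$ of $A$, the map $A_\fp\to(S_\infty)_\fP$ is regular and $\Phi$ is $c$-stable over $A_\fp$.

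\begin{lemma}\label{bounded}
Let $(S_i)$ be $c$-controlled and $0<c'<c$. There is a constant $C$ such that, for almost all $i$, every $c'$-unstable pair over $S_i$ has $\lambda,\sigma\le C$.
\end{lemma}
\begin{proof}
We use induction on $h=\dim S_i$, the case $h=0$ being clear. Fix $c''$ with $c'<c''<c$. If the assertion fails, there are $c'$-unstable pairs $(L',P')$ over $S_i$ with $\sigma\to\infty$. (We omit the index $i$ on pairs.) Then
\begin{equation}\label{defect}
c''\sigma-2^h\lambda\lra\infty\,.
\end{equation}

\emph{Step 1: a generic hyperplane.} Let $y_1,\dots,y_h$ be regular parameters of $S_i$. Let $S_i'$ be the localization of $S_i[T_1,\dots,T_h]$ at the ideal generated by $\fm_{S_i}$, and put $x=\sum T_ly_l$. The map $S_\infty\to S'_\infty$ sends regular parameters to regular parameters, so it is flat. Its closed fiber is an ultraproduct of separable field extensions, which is separable by Mac Lane's criterion. By Thm.~\ref{quoted} (ii) the map is regular, so $(S'_i)$ is $c$-controlled.

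The derivations $\partial/\partial T_l$ induce $S_\infty$-derivations of $S'_\infty$ that send $x$ to $y_l$. Away from the closed point one of the $y_l$ is a unit. There $x$ is a unit or a regular parameter in each local ring of each geometric fiber of $S_\infty\to S'_\infty$. Hence $S_\infty\to S'_\infty/x$ is regular away from the closed point, and $(S'_i/x)$ is $c$-controlled as well. Pairs over $S_i$ extend to $S_i'$ with the same colengths, so we may replace $S_i$ by $S_i'$.

\emph{Step 2: reduction to bounded layers.} Let $\lambda_j$ and $\sigma_j$ be the colengths of
\[
(L':x^j)+xL_{S_i}\qquad\text{and}\qquad(P':x^j)+xP_{S_i}\,.
\]
These modules form a chain over $S_i/x$. The numbers $\lambda_j$ and $\sigma_j$ are the lengths of the layers of the $x$-adic filtrations of $L_{S_i}/L'$ and $P_{S_i}/P'$. They are nonincreasing, with sums $\lambda$ and $\sigma$. If $2^{h-1}\lambda_j\ge c''\sigma_{2j}$, then
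\[
c''(\sigma_{2j}+\sigma_{2j+1})-2^h\lambda_j\le0\,.
\]
By \eqref{defect} there is thus a least $j_0$ with $2^{h-1}\lambda_{j_0}<c''\sigma_{2j_0}$, and replacing the pair by $\bigl((L':x^{j_0}),(P':x^{2j_0})\bigr)$ preserves \eqref{defect}. The top layers now form a $c''$-unstable pair over $S_i/x$. By induction, all $\lambda_j$ and $\sigma_j$ are bounded by a constant $C_1$ for almost all $i$.

\emph{Step 3: passage to the limit.} Let $J$ be the least index with $\lambda_J=\sigma_J=0$. Then $\sigma\le C_1J$, so $J\to\infty$. Also $J\le\lambda+\sigma\le(1+c)\sigma$. Fix an integer $m\ge1$ and put $\tau=\lceil J/m\rceil$, so that $\tau\to\infty$. Let $L_j\subseteq L_{S_\infty}$ and $P_j\subseteq P_{S_\infty}$ be the limits of $(L':x^{j\tau})$ and $(P':x^{j\tau})$. Let $M_j$ and $N_j$ be the quotients by them, which vanish for $j\ge m$. For each fixed $e$ and almost all $i$,
\[
\begin{split}
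\len(M_j/x^eM_j)&=\lambda_{j\tau}+\dots+\lambda_{j\tau+e-1}\le e\lambda_{j\tau}\,,\\
\len(N_j/x^eN_j)&=\sigma_{j\tau}+\dots+\sigma_{j\tau+e-1}\ge e\sigma_{(j+1)\tau}\,.
\end{split}
\]
So $M_j$ and $N_j$ have dimension $\le1$. For each of these modules $M$,
\[
\lim_{e\to\infty}\frac{\len(M/x^eM)}e=\sum_\fP\len(M_\fP)\cdot\len\bigl(S_\infty/(\fP,x)\bigr)\,,
\]
where $\fP$ runs over the primes of height $h-1$ not containing $x$. At each such $\fP$ the modules $L_j,P_j$ localize to a chain, to which Lemma~\ref{basechange} (ii) applies. Summing the resulting inequalities with the above weights, we obtain for almost all $i$
\[
2^h\sum_{j\ge0}\lambda_{j\tau}\ \ge\ c\sum_{j\ge1}\sigma_{j\tau}\,.
\]
Multiply by $\tau$. By monotonicity, $2^h(\lambda+C_1\tau)\ge c(\sigma-C_1\tau)$. Together with $2^h\lambda\le c''\sigma$, this gives
\[
(c-c'')\sigma\ \le\ (2^h+c)\,C_1\left(\frac{(1+c)\sigma}m+1\right).
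\]
For $m$ large, this contradicts $\sigma\to\infty$.
\end{proof}

\begin{prop}\label{minimize}
Assume that $\Phi$ is $c$-stable over $\Frac(A)$, and let $0<c'<c$. Then there are submodules $L'\subseteq L$ and $P'\subseteq P$ with torsion quotients such that $\Phi$ restricts to a system $L'\times L'\to P'$ that is $c'$-stable over $A_\fp$ for every prime $\fp$.
\end{prop}
\begin{proof}
We proceed by height, lowering the constant a little at each of the $\dim A$ steps. So assume that $\Phi$ is $c$-stable at all primes of height $<h$. We shall make it $c'$-stable at the primes of height $h$ without changing it at those of smaller height.

Let $(\fq_i)$ be any sequence of primes of height $h$, and put $S_i=A_{\fq_i}$. Let $\fp$ be the prime of elements that lie in almost all $\fq_i$. Being finitely generated, it is contained in almost all $\fq_i$. We claim that the local homomorphism $A_\fp\to S_\infty$ is regular. Let $\kappa_1/\kappa(\fp)$ be a finite purely inseparable extension. By excellence there is $g\notin\fp$ such that $(A/\fp)[1/g]$ is regular and its normalization $D$ in $\kappa_1$ is regular, finite and free over it. For almost all $i$, the ring $D\otimes_AS_i$ is regular local of dimension $h-\hgt\fp$. The cataproduct of these rings is
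\[
D\otimes_AS_\infty=\kappa_1\otimes_{\kappa(\fp)}S_\infty/\fp S_\infty\,,
\]
because the lengths of the rings $D\otimes_A\kappa(\fq_i)$ are bounded. Thus the closed fiber of $A_\fp\to S_\infty$ is geometrically regular of dimension $\dim S_\infty-\dim A_\fp$. As both rings are regular, the map is flat, and the claim follows from Thm.~\ref{quoted} (ii). By flatness, nonmaximal primes of $S_\infty$ lie over primes of height $<h$. Hence $(S_i)$ is $c$-controlled.

Suppose that the $\fq_i$ are distinct and that there is a $c'$-unstable pair over each $S_i$. By Lemma~\ref{bounded}, the limit of these pairs is a $c'$-unstable pair over $S_\infty$. But $\hgt\fp<h$, so this contradicts Lemma~\ref{basechange} (i). Therefore only finitely many primes $\fq$ of height $h$ carry a $c'$-unstable pair.

For such a $\fq$, Lemma~\ref{bounded} applied to the constant sequence shows that $c'\sigma-2^h\lambda$ attains a maximum among the pairs over $A_\fq$. Replace $L$ and $P$ by the preimages of a maximizing pair. By maximality the new system is $c'$-stable over $A_\fq$. It agrees with the old one at all primes not containing $\fq$. Repeating this for each $\fq$ completes the step.
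\end{proof}

\subsection{Zeros of stable systems}

The following count is a variant of the one in \cite{HB}.

\begin{lemma}\label{count}
Let $\kappa$ be an infinite algebraic extension of a finite field of odd characteristic. Let $\Phi:V\times V\to W$ be a symmetric bilinear map of finite-dimensional $\kappa$-vector spaces, with $V\neq0$. For a subspace $U\subseteq V$, let $\sigma(U)$ be the codimension of the span of $\Phi(U,U)$ in $W$. Assume that $\sigma(V)=0$ and that $2\sigma(U)<\mathrm{codim}\,U$ for all $U\ne V$.

Then there is $0\ne v\in V$ with $\Phi(v,v)=0$ and $\Phi(v,V)=W$.
\end{lemma}
\begin{proof}
We may assume $W\ne0$. For $\phi\in W^*$, let $U_\phi$ be the radical of the form $\phi\circ\Phi$. Let $Y_{ij}\subseteq W^*\times W^*$ be the locally closed subscheme of those $(\phi,\psi)$ for which $\phi\circ\Phi$ has constant rank $i$ and the restriction of $\psi\circ\Phi$ to $U_\phi$ has constant rank $j$. Let $(\dot\phi,\dot\psi)$ be a tangent vector to $Y_{ij}$ at a $\kappa$-point. Then $\dot\phi\circ\Phi$ vanishes on $U_\phi\times U_\phi$, and $U_\phi$ has codimension $i$. If $\dot\phi=0$, then $\dot\psi\circ\Phi$ likewise vanishes on the radical of $\psi\circ\Phi|_{U_\phi}$, which has codimension $i+j$ in $V$. So for $(i,j)\ne(0,0)$, all $\kappa$-points of $Y_{ij}$ lie in the open subset where the tangent space has dimension $\le i+(j-1)/2$. The only $\kappa$-point of $Y_{00}$ is $(0,0)$.

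Descend everything to a finite field $\mathbb F_s\subseteq\kappa$, let $s$ tend to infinity, and let $\mathbf e$ be a nontrivial additive character of $\mathbb F_s$. Counting over $\mathbb F_s$, we have
\[
Z_\phi:=\#\{v\in U_\phi\mid\Phi(v,v)=0\}=s^{-\dim W}\sum_\psi\sum_{v\in U_\phi}\mathbf e\bigl(\psi(\Phi(v,v))\bigr)\,.
\]
For $(\phi,\psi)\in Y_{ij}(\mathbb F_s)$, the inner Gauss sum has absolute value $s^{\dim V-i-j/2}$. For $(i,j)\ne(0,0)$ there are $O(s^{i+(j-1)/2})$ such points. Hence
\[
Z_0-\sum_{\phi\ne0}Z_\phi=s^{\dim V-\dim W}\bigl(1+O(s^{-1/2})\bigr)\,.
\]
For large $s$, some zero $v$ therefore lies in no $U_\phi$ with $\phi\ne0$. This means that $\Phi(v,V)=W$.
\end{proof}

\begin{proof}[Proof of Prop.~$\ref{ubound}$]
By Thm.~\ref{quoted} (i), the completion of $R$ is a domain and we may assume that $R$ is complete. By Cohen's theorem it is finite over a subring $R_0$ of the form $k[\![t_1,\dots,t_n]\!]$ or $W(k)[\![t_2,\dots,t_n]\!]$. Put $m=[K:\Frac(R_0)]$. If $q$ is a form of rank $r>2^{n+1}$ over $K$, the equation $q=0$ amounts to $m$ quadratic equations in $rm$ variables over $R_0$.

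Let $\kappa$ be the union of the extensions of $k$ of odd degree, $R_1$ the union of the corresponding finite \'etale extensions of $R_0$, and $A$ the completion of $R_1$. The ring $R_1$ is henselian, regular and excellent. It suffices to find a nontrivial solution over $A$. Indeed, Thm.~\ref{quoted} (i) then gives one over $R_1$. So $q$ becomes isotropic over an extension of $K$ of odd degree, and Springer's theorem applies.

Write the equations as $\Phi(v,v)=0$ for a system with $L=A^{rm}$ and $P=A^m$. Choose $c,c'$ with $2^{n+1}<c'<c<r$. Replace $L$ and $P$ by the preimages of a pair over $\Frac(A)$ that maximizes $c\sigma-\lambda$. This pair has $\lambda\le c\sigma<rm$, so $L$ remains nonzero, and $\Phi$ is now $c$-stable over $\Frac(A)$. By Prop.~\ref{minimize} we may further assume that $\Phi$ is $c'$-stable over $A$.

Put $\fm=\fm_A$. Since $c'>2\cdot2^n$, Lemma~\ref{count} applies to $V=L/\fm L$ and $W=P/\fm P$. By Nakayama's lemma, we get $v\in L\setminus\fm L$ with $\Phi(v,v)\in\fm P$ and $\Phi(v,L)=P$. If $\Phi(v,v)\in\fm^jP$ with $j\ge1$, choose $w\in\fm^jL$ with $2\Phi(v,w)=\Phi(v,v)$. Then
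\[
\Phi(v-w,v-w)=\Phi(w,w)\in\fm^{2j}P\,.
\]
Iterating, we converge to a nonzero solution.
\end{proof}

\begin{proof}[Proof of Thm.~$\ref{thmA}$]
Let $q$ be locally isotropic of rank $\ge2^n+3$. We may assume that it is nonsingular over $R[1/f]$ for some nonzero $f\in\fm_R$. By Prop.~\ref{rankone} it satisfies condition (a) of Thm.~\ref{thmD}. Prop.~\ref{ubound}, applied to $R/\fp$, gives $u(\kappa(\fp))\le2^{n+1-\hgt\fp}$ for every prime $\fp\not\ni f$. Now apply Coro.~\ref{corou} with $N=n+1$.
\end{proof}

\section{Failure of the local-global principle}\label{sec5}

In this section $R$ is an excellent henselian regular local ring of dimension $n\ge3$, with regular parameters $x,y,z,x_4,\dots,x_n$, fraction field $K$, and any residue field $k$ of characteristic $\neq2$. Put
\[
\begin{gathered}
F=F_3=z^2-xy\,,\qquad t=x-y^2,\qquad F_j=F+t^4x_j\quad(4\le j\le n)\,,\\
a=1+t^4/F\,,\qquad d=t^2-4yF=(x+y^2)^2-4yz^2 .
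\end{gathered}
\]
Let $e\ge0$, and let $\epsilon_1,\dots,\epsilon_e\in R^*$ be such that the symbol $\alpha_0=(\epsilon_1,\dots,\epsilon_e)$ is nonzero over $k$. We shall use the Pfister form
\[
\varphi=\langle\!\langle\epsilon_1,\dots,\epsilon_e,\,x,\,a,\,F_4,\dots,F_n\rangle\!\rangle
\]
of rank $2^{n+e-1}$ and the binary form
\[
\beta=2\bigl(yzT_1^2+(x+y^2)T_1T_2+zT_2^2\bigr)\ \cong\ 2z\langle1,-d\rangle\,.
\]

\subsection{An anisotropic form}

\begin{prop}\label{aniso}
The form $\varphi\perp-\beta$ is anisotropic over $K$.
\end{prop}
\begin{proof}
Suppose it is isotropic. Then $\varphi$ represents a nonzero value $c=\beta(v)$, and after scaling we may assume that $v\in R^2$ has coprime coordinates. If $\alpha$ denotes the symbol of $\varphi$, then
\begin{equation}\label{cup}
\alpha\cup(c)=0\,.
\end{equation}

\emph{Step 1: a parity invariant.} The ring $\overline R=R/(F,x_4,\dots,x_n)$ has graded ring $k[x,y,z]/(z^2-xy)$. So it is a normal domain of dimension $2$, and for a nonzero nonunit $g$ the multiplicity of $\overline R/g$ is twice the order of $g$. For a height $1$ prime $\gamma$ of $\overline R$, let $m(\gamma)$ be the multiplicity of $\overline R/\gamma$. Extended linearly, $m$ is even on principal divisors. The ring $\overline R/t$ is the quotient of a regular local ring with parameters $y,z$ by $z^2-y^3$. Hence $t\overline R$ is prime, with $m(t\overline R)=2$. For the Dedekind ring $D=\overline R[1/t]$, we therefore have a homomorphism
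\[
\chi:\Pic(D)\lra\mathbb Z/2\,,\qquad\gamma\longmapsto m(\gamma)\,.
\]
It takes the value $1$ on the prime ideal $(x,z)$.

\emph{Step 2: choice of a point.} Adjoin square roots of $d$ and of $F+t^4$ to the ring $R\bigl[1/(td(F+t^4))\bigr]$. The resulting \'etale $R$-algebra maps onto $D$, the roots going to $t$ and $t^2$. Let $A$ be the connected component through which this map factors. Along $\Spec D$, the kernel of $A\to D$ is generated by $F_3,\dots,F_n$. Over $A$ the form $\beta$ is hyperbolic:
\[
A^2=\mathcal L_1\oplus\mathcal L_2\,,
\]
with isotropic invertible modules that are dual to each other. Since $\beta(z,-x)=2yzF$, one of the modules $\mathcal L_i\otimes D$ is the line through $(z,-x)$, which is isomorphic to $(x,z)^{-1}$. Thus $\chi(\mathcal L_1\otimes D)=1$.

Write $v=v_1+v_2$ with $v_i\in\mathcal L_i$. As $c\ne0$, we have $v_1\ne0$. Working at the generic point of $\Spec D$, divide $v_1$ by the highest possible power of $F_3$ and restrict it to $F_3=0$. Then do the same with $F_4,\dots,F_n$ in turn. The result is a nonzero rational section $\bar v_1$ of $\mathcal L_1\otimes D$. Hence there is a maximal ideal $\gamma$ of $D$ such that
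\[
m(\gamma)\ \text{ and }\ \mathrm{ord}_\gamma(\bar v_1)\ \text{ are both odd.}
\]
The normalization of $\overline R/\gamma$ is a discrete valuation ring. If $\nu$ is its valuation and $k'$ its residue field, then $m(\gamma)=[k':k]\min\{\nu(x),\nu(y),\nu(z)\}$. Since $z^2=xy$ in $\overline R$, the minimum is attained at some $\pi\in\{x,y\}$. So $\pi\notin\gamma$, and $[k':k]$ and $\nu(\pi)$ are odd. Taking the residue at $\nu$, we see that
\begin{equation}\label{nonzero}
\alpha_0\cup(\pi)\ne0\quad\text{over }\kappa(\gamma)\,.
\end{equation}

\emph{Step 3: residues.} Let $\mathcal O$ be the local ring of $A$ at $\gamma$. It is regular, and $F_3,\dots,F_n$ are part of a regular system of parameters, with quotient $D_\gamma$. In dual bases of $\mathcal L_1$ and $\mathcal L_2$ over $\mathcal O$, the vector $v$ has coordinates $c_1,c_2$ with $c=c_1c_2$. They are coprime, since $\mathcal O$ is flat over $R$.

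Over $\Frac(\mathcal O)$ we have $(a)=(F)$, because $aF=F+t^4$ is a square. We also have $(x,F)=(y,F)$, because $xy+F=z^2$. Thus $\alpha=\alpha_0\cup(\pi,F_3,\dots,F_n)$. By \eqref{cup},
\[
\theta:=\alpha\cup(c_1)=\alpha\cup(c_2)\,.
\]
As $c_1$ and $c_2$ are coprime, $\theta$ is unramified at all height $1$ primes of $\mathcal O$ other than the $(F_j)$. By Thm.~\ref{quoted} (v), its residue at $F_3$ is unramified at all height $1$ primes of $\mathcal O/F_3$ other than $(F_4),\dots,(F_n)$. Continuing in this way, we find that the iterated residue of $\theta$ along $F_3,\dots,F_n$ is unramified on $D_\gamma$.

This iterated residue is $\alpha_0\cup(\pi,\pm\bar c_1)$, where $\bar c_1$ is the coordinate of $\bar v_1$. Since $\bar c_1$ has odd order at $\gamma$, its residue at $\gamma$ is $\alpha_0\cup(\pi)$. This contradicts \eqref{nonzero}.
\end{proof}

\subsection{Local isotropy}

Put $f=x\,t\,d\,(F+t^4)\,F_3\cdots F_n$. The forms $\varphi$ and $\beta$ are nonsingular over $R[1/f]$, and $\varphi\perp-\beta$ contains
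\[
q_4=\langle1,-a\rangle\perp-\beta\,.
\]

\begin{lemma}\label{local}
Let $\fp$ be a prime of $R[1/f]$, possibly zero. Let $w$ be a rank $1$ valuation of $\kappa(\fp)$ with $w(R)\ge0$ and $w(f)>0$. Then $q_4$ is isotropic over $\kappa(\fp)_w$.
\end{lemma}
\begin{proof}
Let $\fc\ni f$ be the center of $w$ on $R$. Note that $q_4$ is isotropic whenever $a$ or $d$ is a square.

Suppose first that $t\in\fc$. If $w(F)<4w(t)$, then $a$ is a square in $\kappa(\fp)_w$. Otherwise $d=t^2(1-4yF/t^2)$ is a square.

Now suppose that $t\notin\fc$, and recall that the elements of $1+\fm_R$ are squares in $R$. If $\fc$ contains $F+t^4$ or some $F_j$, then $F\equiv-t^4g\bmod\fc$ with $g\in R$. So $d\equiv t^2(1+4yt^2g)$ is a nonzero square in $\kappa(\fc)$. If $d\in\fc$, then $4yF\equiv t^2$, so $F\notin\fc$ and $a\equiv1+4yt^2$ is a nonzero square in $\kappa(\fc)$. In the remaining case $x\in\fc$ and $F\notin\fc$. Then $y,z\notin\fc$ and $a\equiv1+y^8/z^2$, so that
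\[
\left(\frac{z+y^4}{y^2}\right)^2-a\left(\frac z{y^2}\right)^2=2z=\beta(0,1)\quad\text{in }\kappa(\fc)\,.
\]
This is a smooth zero of $q_4$ over $\kappa(\fc)$. In all three cases Hensel's lemma applies.
\end{proof}

\begin{proof}[Proof of Thm.~$\ref{thmB}$]
Take $e=1$, with $\epsilon_1$ a nonsquare in $k$, so that $\varphi$ has rank $2^n$. Let $\psi$ consist of $r-2$ of the diagonal entries of $\varphi$, including $1$ and $-a$. The form $q=\psi\perp-\beta$ has rank $r$, contains $q_4$, and is anisotropic by Prop.~\ref{aniso}.

Let $v\in\Omega_R$. If $v(f)>0$, then $q$ is isotropic over $K_v$ by Lemma~\ref{local}. Otherwise the center of $v$ is a nonzero prime $\fp\not\ni f$, and by Hensel's lemma it suffices to show that $q$ is isotropic over $\kappa(\fp)$. The ring $R/\fp$ has dimension $\le n-1$. Over it, $q$ satisfies condition (a) of Thm.~\ref{thmD} by Lemma~\ref{local}. Since $r\ge2^{n-1}+3$, Prop.~\ref{ubound} allows us to apply Coro.~\ref{corou} to $R/\fp$ with $N=n$.
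\end{proof}

\subsection{Some corollaries}

\begin{lemma}\label{dimthree}
If $n=3$, then $q_4$ is locally isotropic over $K$.
\end{lemma}
\begin{proof}
As above, it suffices to show that $q_4$ is isotropic over $\kappa(\fp)$ for each nonzero prime $\fp\not\ni f$. If $\dim R/\fp=1$, then $\kappa(\fp)$ has a henselian discrete valuation that is positive on $f$, and Lemma~\ref{local} gives the result. Let $\dim R/\fp=2$ and $w\in\Omega_{R/\fp}$. Then $q_4$ is isotropic over $\kappa(\fp)_w$, by Lemma~\ref{local} if $w(f)>0$, and otherwise by the previous case applied to the center of $w$. We conclude by the local-global principle in rank $4$ for excellent henselian local domains of dimension $2$ (\cite[Thm.~1.1]{Hu12}).
\end{proof}

\begin{proof}[Proof of Coro.~$\ref{coroC}$]
(ii) By Prop.~\ref{aniso} and Lemma~\ref{dimthree}, the principle fails for $4\le r\le2^{e+2}+2$. We can take $e=1$ if $k$ is finite and $e=0$ if $k$ is algebraically closed. If $k$ is formally real, we can take any $e$, with all $\epsilon_i=-1$.

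For finite $k$, the principle holds in ranks $\ge11$ by Thm.~\ref{thmA}. For algebraically closed $k$, we have $u(\kappa(\fp))\le2$ if $\hgt\fp=2$, and $u(\kappa(\fp))\le4$ if $\hgt\fp=1$ by \cite[Thm.~3.6]{CTOP}. So the principle holds in ranks $\ge7$, by Prop.~\ref{rankone} and Coro.~\ref{corou} with $N=3$.

Ranks $2$ and $3$ concern a square class and a quaternion class that vanish over all $K_v$. Since $R$ is regular, such a class comes from $R^*/R^{*2}=k^*/k^{*2}$, or by purity (\cite[Exp.~XVI]{ILO}) from $\Br(R)=\Br(k)$. It vanishes over the residue field of the $\fm_R$-adic order valuation, which is purely transcendental over $k$. Hence it is zero.

(i) The ``if'' part is Thm.~\ref{thmA}. Part (ii) and Thm.~\ref{thmB}, applied in dimensions $3,\dots,n$, give counterexamples in all ranks from $4$ to $2^n+2$. Rank $2$ fails in dimension $2$ by \cite[Thm.~1.5]{Ja}. For rank $3$, take a regular $R$ of dimension $3$ and pass to its normalization in $K'=K(\sqrt{ad})$. An anisotropic form of rank $4$ stays anisotropic over its discriminant extension. So $(q_4)_{K'}\cong\langle\!\langle a,2z\rangle\!\rangle$ is anisotropic, and it is locally isotropic by Lemma~\ref{dimthree}. The same then holds for its neighbor $\langle1,-a,-2z\rangle$.
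\end{proof}

\begin{remark}
Let $R$ be the henselization of an $n$-dimensional normal variety over a $C_e$ field $k$ at a rational point. By Tsen--Lang theory, Coro.~\ref{corou} applies with $N=n+e$, so the principle holds in all ranks $\ge2^{n+e-1}+3$. Suppose that $R$ is regular, that $n\ge3$, and that $H^e(k,\mathbb Z/2)$ contains a nonzero symbol. Then $\varphi\perp-\beta$ is a counterexample of rank $2^{n+e-1}+2$, by Lemma~\ref{local} and the bound $u(\kappa(\fp))\le2^{n+e-1}$ for $\fp\neq0$. So the bound is optimal in this case too.
\end{remark}

\begin{question}
For a fixed ring $R$ of dimension $n\ge4$ with finite residue field, our results do not decide the ranks $r\le2^{n-1}+2$. In which of them does the local-global principle hold?
\end{question}

\begin{thebibliography}{HHK15}
\bibitem[An]{An} M. Andr\'e, Localisation de la lissit\'e formelle, \emph{Manuscripta Math.} 13 (1974), 297--307.
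\bibitem[BGG]{BGG} K. J. Becher, D. Grimm and P. Gupta, A local-local principle for quadratic forms over semiglobal fields, arXiv:2611.21870.
\bibitem[BS]{BS} S. M. Bhatwadekar and R. Sridharan, The Euler class group of a Noetherian ring, \emph{Compositio Math.} 122 (2000), 183--222.
\bibitem[CTOP]{CTOP} J.-L. Colliot-Th\'el\`ene, M. Ojanguren and R. Parimala, Quadratic forms over fraction fields of two-dimensional Henselian rings and Brauer groups of related schemes, in \emph{Algebra, Arithmetic and Geometry (Mumbai, 2000)}, Tata Inst. Fund. Res., 2002, 185--217.
\bibitem[CTPS]{CTPS} J.-L. Colliot-Th\'el\`ene, R. Parimala and V. Suresh, Patching and local-global principles for homogeneous spaces over function fields of $p$-adic curves, \emph{Comment. Math. Helv.} 87 (2012), 1011--1033.
\bibitem[EE]{EE} D. Eisenbud and E. G. Evans, Generating modules efficiently: theorems from algebraic $K$-theory, \emph{J. Algebra} 27 (1973), 278--305.
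\bibitem[HHK09]{HHK09} D. Harbater, J. Hartmann and D. Krashen, Applications of patching to quadratic forms and central simple algebras, \emph{Invent. Math.} 178 (2009), 231--263.
\bibitem[HHK15]{HHK15} D. Harbater, J. Hartmann and D. Krashen, Refinements to patching and applications to field invariants, \emph{Int. Math. Res. Not.} (2015), 10399--10450.
\bibitem[HB]{HB} D. R. Heath-Brown, Zeros of systems of $\mathfrak p$-adic quadratic forms, \emph{Compos. Math.} 146 (2010), 271--287.
\bibitem[Hu12]{Hu12} Y. Hu, Local-global principle for quadratic forms over fraction fields of two-dimensional henselian domains, \emph{Ann. Inst. Fourier} 62 (2012), 2131--2143.
\bibitem[Hu13]{Hu13} Y. Hu, Division algebras and quadratic forms over fraction fields of two-dimensional henselian domains, \emph{Algebra Number Theory} 7 (2013), 1919--1952; arXiv:1105.2051.
\bibitem[ILO]{ILO} L. Illusie, Y. Laszlo and F. Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque 363--364 (2014).
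\bibitem[Ja]{Ja} P. Jaworski, On the strong Hasse principle for fields of quotients of power series rings in two variables, \emph{Math. Z.} 236 (2001), 531--566.
\bibitem[Ka]{Ka} K. Kato, A Hasse principle for two-dimensional global fields, \emph{J. reine angew. Math.} 366 (1986), 142--181.
\bibitem[Lam]{Lam} T. Y. Lam, \emph{Introduction to Quadratic Forms over Fields}, Grad. Stud. Math. 67, Amer. Math. Soc., 2005.
\bibitem[Le]{Le} D. B. Leep, The $u$-invariant of $p$-adic function fields, \emph{J. reine angew. Math.} 679 (2013), 65--73.
\bibitem[Me1]{Me1} V. Mehmeti, Patching over Berkovich curves and quadratic forms, \emph{Compos. Math.} 155 (2019), 2399--2438.
\bibitem[Me2]{Me2} V. Mehmeti, Patching over analytic fibers and the local-global principle, arXiv:1911.00146.
\bibitem[Po]{Po} D. Popescu, General N\'eron desingularization and approximation, \emph{Nagoya Math. J.} 104 (1986), 85--115.
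\bibitem[Sch]{Sch} H. Schoutens, \emph{The Use of Ultraproducts in Commutative Algebra}, Lecture Notes in Math. 1999, Springer, 2010.
\end{thebibliography}

\end{document}
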